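# Baxter's relations and their converse for all basic quantum loop superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct asymptotic modules and prove generalized Baxter relations for the quantum loop superalgebra of every basic Lie superalgebra, including $D(2,1;\alpha)$, $F(4)$ and $G(3)$, and for every Dynkin diagram. We classify the finite-dimensional simple modules. We then prove a converse: a Laurent polynomial in ratios of asymptotic modules is the class of a virtual finite-dimensional module if and only if its poles cancel under the Bethe equations.

## 1. Known results and what is new

Frenkel and Hernandez [FH] proved generalized Baxter relations for untwisted quantum affine algebras. Zhang [Z1] constructed asymptotic modules for $\mathfrak{gl}(M|N)$ with its standard Dynkin diagram and expressed every finite-dimensional class through their ratios; see also [Z2]. He proposed extending the construction to other types, naming $D(2,1;\alpha)$.

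The best related results I know are the following.

- Neguț [N1, N2] developed category $\mathcal O$ and a coproduct for general quantum loop algebras. Neguț and Tsymbaliuk [NT] proved shuffle realizations in super types $A,B,C,D$.
- Finite-dimensional simple modules are classified in type $A$ [Z0, LZ]. For orthosymplectic *Yangians*, Huang and Lu [HL] completed the classification begun by Molev and Ragoucy. For quantum affine superalgebras, Dahiya and Mukhin [DM] list the problem as open in general, and construct the smallest modules in the exceptional types.
- For Lie algebras, Frenkel and Mukhin [FM] determined the image of the $q$-character map by one condition per node. Lee [Le] proposes a description of this kind in super type $A$ and leaves it open.

Theorem A below extends Zhang's theorem to all types and diagrams. The main new results are the classification (Theorem B) and the converse of Baxter's relations (Theorem C). Both rest on a type-independent construction of odd reflections of currents.

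We work with Drinfeld's current presentation and the fusion product. We neither use nor prove the isomorphism with the Drinfeld–Jimbo presentation, which is open in general [DM].

## 2. Setting and results

### Root data

Let $\mathfrak g$ be $\mathfrak{sl}(m|n)$ with $m+n\ge3$, $\mathfrak{osp}(m|2n)$, $D(2,1;\alpha)$, $F(4)$ or $G(3)$. Let $\Pi=\{\alpha_i\}_{i\in I}$ be any base. For $\mathfrak{sl}(n|n)$ we use the roots of $\mathfrak{gl}(n|n)$.

A node is *even*, *isotropic*, or *black* (odd and non-isotropic). Write $i\sim j$ if $i\ne j$ and $(\alpha_i,\alpha_j)\ne0$. The *odd reflection* at an isotropic node, which we label $0$, gives the base $\Pi'$ with
$$\alpha_0'=-\alpha_0,\qquad \alpha'_j=\alpha_j+\alpha_0\ \ (j\sim0),\qquad \alpha_j'=\alpha_j\ \text{ otherwise}.$$

We use three standard facts. The first two are read off from the list of Dynkin diagrams [FSS]; for the third see [S].

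**(R1)** If $j$ is non-isotropic and $k\sim j$, then $h_{jk}=-2(\alpha_j,\alpha_k)/(\alpha_j,\alpha_j)$ is a positive integer. It equals $2$ if $j$ is black, and is at most $2$ if $k$ is isotropic.

**(R2)** If $i,j,k$ are pairwise adjacent, then $(\alpha_i,\alpha_j)+(\alpha_j,\alpha_k)+(\alpha_k,\alpha_i)=0$.

**(R3)** The set $\mathcal B$ of bases obtained from $\Pi$ by odd reflections consists of all bases with the same positive even roots. For each simple root $\gamma$ of $\mathfrak g_{\bar0}$, some base in $\mathcal B$ contains $\gamma$ or $\gamma/2$.

Fix $\log q$. Assume that $q^{(\alpha,\beta)}$ is not a root of unity for any roots with $(\alpha,\beta)\neq0$. Put $q_{ij}=q^{(\alpha_i,\alpha_j)}$, and let $\Gamma\subset\mathbb C^\times$ be the group these numbers generate. Put $s_{ij}=-1$ if $i,j$ are both odd, and $s_{ij}=1$ otherwise. Define
$$g_t(z,w)=\frac{tz-w}{z-tw},\qquad g_{ij}=g_{q_{ij}},$$
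except that at a black node $g_{ii}=g_{t^2}\,g_{1/t}$ with $t=q_{ii}$. These conventions agree with [NT] and [DM].

### The algebra

Let $\oint F\,dz$ be the coefficient of $z^{-1}$ in the expansion of $F$ at $\infty$, minus the same coefficient at $0$. For rational $F$ this is the sum of the residues in $\mathbb C^\times$.

The algebra $U$ has generators $e_i[P]$ and $f_i[P]$, linear in $P\in\mathbb C[z^{\pm1}]$. We view them as the values of distributions $e_i(z)$ and $f_i(z)$. It also has commuting generators given by the coefficients of series $\phi_i^\pm(z)\in U[[z^{\mp1}]]$, with $\phi_i^+(\infty)\phi_i^-(0)=1$. We view these series as the two expansions of $\phi_i(z)$. The relations are
$$\phi_i(z)e_j(w)=g_{ij}(z,w)\,e_j(w)\phi_i(z),\qquad f_j(w)\phi_i(z)=g_{ij}(z,w)\,\phi_i(z)f_j(w),\tag1$$
$$e_i[P]f_j[R]-s_{ij}f_j[R]e_i[P]=\delta_{ij}\oint PR\,\phi_i\,dz.\tag2$$

The quadratic and Serre relations hold automatically on simple modules (Section 3), so omitting them does not affect our results. The *mirror* is the anti-automorphism that exchanges $e_i$ with $f_i$ and fixes $\phi_i$.

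### Characters

Category $\mathcal O$ consists of the $\mathbb Z\Pi$-graded modules with finite-dimensional graded pieces whose degrees lie in finitely many cones $\mu-\mathbb N\Pi$. Here $\deg e_i=\alpha_i=-\deg f_i$.

A simple object has a highest vector $\omega$, of some degree $\mu$, on which $\phi_i^\pm$ has an eigenvalue $\psi_i^\pm$. Some $P\ne0$ has $f_i[P]\omega=0$, and then (2) gives $P(\psi_i^+-\psi_i^-)=0$. So $\psi_i$ is rational, with $\psi_i(0)\psi_i(\infty)=1$.

The divisor of $\psi_i$ determines it up to sign. We identify modules related by the sign automorphisms $(e_i,\phi_i)\mapsto(-e_i,-\phi_i)$, and record $(\mu,\psi)$ as a monomial
$$m=y^\mu\prod_{i\in I,\,a\in\mathbb C^\times}Q_{i,a}^{\nu_{i,a}(m)},\qquad \nu_{i,a}(m)=\operatorname{ord}_a\psi_i,\qquad \sum_a\nu_{i,a}(m)=0 .$$
The simple module is denoted $L(m)$ or $L(\psi)$.

These monomials form a free abelian group, with integral group ring $\mathcal Y$. The $q$-character $\chi_q(V)$ is the sum of the monomials of the joint generalized eigenvalues of the $\phi_i$, with multiplicities.

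Let $\widehat{\mathcal Y}$ consist of the sums $\sum c_m m$ with finitely many terms in each degree, and with degrees in finitely many cones. The completed Grothendieck group $K_0(\mathcal O)$ consists of the corresponding sums $\sum c_m[L(m)]$.

Let $A_{i,a}$ be the monomial of $\big(\alpha_i,(g_{ji}(z,a))_{j\in I}\big)$. Each factor $g_t$ of $g_{ji}$ contributes $Q_{j,a/t}/Q_{j,at}$ to it.

### Results

**Theorem A (Baxter relations).**

1. Every $L(m)$ lies in $\mathcal O$, and $\chi_q(L(m))$ is $m$ times a series in the $A_{i,a}^{-1}$ with constant term $1$. Hence $\chi_q:K_0(\mathcal O)\to\widehat{\mathcal Y}$ is bijective. In the resulting ring structure, $[L(m)][L(n)]$ is the class of a highest weight module, the *fusion product*.
2. For each $i\in I$ and $b\in\mathbb C^\times$ there is an *asymptotic module* $W_{i,b}\in\mathcal O$ with highest monomial $Q_{i,b}/Q_{i,1}$, which is simple if $b\notin\Gamma$. It satisfies
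$$\chi_q(W_{i,b})=\frac{Q_{i,b}}{Q_{i,1}}\,\chi_i,$$
with $\chi_i$ independent of $b$. For any sequence of distinct $b_k$, the normalized $q$-characters of $L(Q_{i,b_k}/Q_{i,1})$ converge to $\chi_i$.
3. For every $V\in\mathcal O$, the class $[V]$ is obtained from $\chi_q(V)$ by substituting $Q_{i,b}\mapsto[W_{i,b}]$ and $y^\mu\mapsto[L(y^\mu)]$.

The modules $L(y^\mu)$ are one-dimensional. The product in (1) agrees with the tensor product for any coproduct that makes $\chi_q$ multiplicative, as in [Z1].

Put $\theta_j=q_{jj}$ for even $j$, and $\theta_j=q_{jj}^2$ for black $j$. Call $m$ *$j$-dominant* if $\psi_j$ is proportional to $D(\theta_jz)/D(z)$ for a polynomial $D$. At an isotropic node, every monomial counts as dominant.

Suppose $0$ is isotropic. Let $a_1,\dots,a_d$ be the poles and $b_1,\dots,b_d$ the zeros of $\psi_0$, with multiplicity. Put $t_j=q_{0j}$. The *odd reflection* $m'$ of $m$ has degree $\mu-d\alpha_0$ and components
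$$\psi_0'=\psi_0^{-1},\qquad \psi_j'(z)=\psi_j(z)\,\psi_0(\infty)\prod_{r=1}^d\frac{z-t_jb_r}{t_jz-a_r}\quad(j\sim0).\tag3$$
The other components are unchanged.

**Theorem B (classification).** For each simple root $\gamma$ of $\mathfrak g_{\bar0}$, choose a sequence of odd reflections from $\Pi$ to a base containing $\gamma$ or $\gamma/2$. Then $L(m)$ is finite-dimensional if and only if, for each $\gamma$, the monomial obtained by applying (3) along that sequence is dominant at the node of $\gamma$ or $\gamma/2$.

For example, take $D(2,1;\alpha)$ with its all-odd base, and write $\psi_i=P_i/R_i$ in lowest terms. The even simple roots are the three sums $\alpha_i+\alpha_j$. So $L(\psi)$ is finite-dimensional exactly when there are polynomials $D_{ij}$ with
$$\frac{P_j(z)\,P_i(z/q_{ij})}{R_j(z)\,R_i(q_{ij}z)}=\mathrm{const}\cdot\frac{D_{ij}(q_{ij}^2z)}{D_{ij}(z)}\qquad(1\le i<j\le3).$$

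Call $\chi\in\mathcal Y$ *$j$-regular* if, for all $a\in\mathbb C^\times$ and $k>0$, the sum of its terms with $\nu_{j,a}=-k$ is divisible by $(1+A_{j,a}^{-1})^k$. Call it *regular* if it is $j$-regular for every $j\in I$. This says that the poles along $Q_{j,a}=0$ cancel under the Bethe equation $A_{j,a}=-1$.

**Theorem C (converse).** The map $\chi_q$ is an isomorphism from the Grothendieck ring of finite-dimensional modules in $\mathcal O$ onto the ring of regular elements of $\mathcal Y$. Equivalently, a Laurent polynomial in the $[L(y^\mu)]$ and the ratios $[W_{i,b}]/[W_{i,c}]$ is a virtual finite-dimensional class if and only if it is regular.

Only the nodes of the given diagram enter Theorem C, even when its simple reflections do not generate the Weyl group.

## 3. Simple modules and the proof of Theorem A

We use an integral formula of the kind introduced in [N1]. Let $\zeta_{ij}(z,w)=\pm\prod(tz-w)$ be the numerator of $g_{ij}$. Choose the signs so that
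$$s_{ij}\,g_{ij}(z,w)=-\zeta_{ij}(z,w)/\zeta_{ji}(w,z).$$
For $i=j$ this identity is automatic for all three kinds of node.

The Verma module with highest weight $\psi$ is the free algebra on the $f_i[z^r]$. It is spanned by the values of $f_{i_1}(z_1)\cdots f_{i_n}(z_n)\omega$ on Laurent polynomials $P(z_1,\dots,z_n)$. We call $i_k$ the *colour* of $z_k$. On such a vector,
$$\phi_j(z)\ \text{ multiplies }P\text{ by }\ \psi_j(z)\prod_kg_{ji_k}(z,z_k)^{-1}.\tag4$$
The operator $e_j[R]$ sends $P$ to
$$\sum_{k:\,i_k=j}\ \prod_{l<k}s_{ji_l}\oint R(z_k)\,P\,\psi_j(z_k)\prod_{l>k}g_{ji_l}(z_k,z_l)^{-1}\,dz_k .$$

Apply $e_{j_1}(x_1)\cdots e_{j_n}(x_n)$, evaluated on $R(x_1,\dots,x_n)$, and put the terms over a common denominator. The coefficient of $\omega$ is
$$B_\psi(R,P)=\pm\oint\!\cdots\!\oint\frac{R(x)\,\widetilde P(x)\prod_a\psi_{j_a}(x_a)}{\prod_{a<b}\zeta_{j_bj_a}(x_b,x_a)}\,dx,\tag5$$
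where
$$\widetilde P(x)=\sum_{\sigma:\ j_{\sigma k}=i_k}\operatorname{sgn}(\sigma)\,P(x_{\sigma1},\dots,x_{\sigma n})\prod_{k<l}\zeta_{i_li_k}(x_{\sigma l},x_{\sigma k}).$$
The sign in (5) depends only on $j_1,\dots,j_n$. The variable $x_a$ runs over the boundary of the annulus $r_a^{-1}<|x_a|<r_a$, with $1\ll r_1\ll\dots\ll r_n$. The module $L(\psi)$ is the quotient of the Verma module by the radical of $B_\psi$.

We draw three consequences.

**Finiteness.** Let $d_j$ be the denominator of $\psi_j$. Let $J$ be the ideal generated by the elements
$$d_{j_b}(x_b)\prod_{a<b}\zeta_{j_bj_a}(x_b,x_a),\qquad 1\le b\le n.$$
This system is triangular. So $J$ has finite codimension, and the coordinates of its zeros lie in the $\Gamma$-orbits of the poles of $\psi$.

Integrating in the order $x_n,\dots,x_1$ shows that (5) vanishes when $R\widetilde P\in J$. Hence $L(\psi)\in\mathcal O$. Moreover, on each graded piece $e_i[P]$ and $f_i[P]$ depend only on finite jets of $P$ at finitely many points. We may therefore use test functions that are holomorphic only near those points.

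**Symmetric polynomials act.** If $\lambda$ is symmetric in the variables of each colour, then $B_\psi(R,\lambda P)=B_\psi(\lambda R,P)$. So multiplication by $\lambda$ acts on the corresponding graded piece of $L(\psi)$. Its joint generalized eigenspaces $L_{\mathbf x}$ are indexed by coloured multisets $\mathbf x$.

By (4), $L_{\mathbf x}$ has monomial $m\prod_{(i,a)\in\mathbf x}A_{i,a}^{-1}$. This gives the form of $\chi_q(L(m))$ in A(1). Also, each $\phi_j(z)$ is rational, and it is regular and invertible outside the set $S(\psi)$ of $\Gamma$-translates of the zeros and poles of $\psi$.

**Further relations.** Up to signs and Vandermonde factors, $P\mapsto\widetilde P$ is the homomorphism to the shuffle algebra. So all shuffle relations among the $f_i$ hold on $L(\psi)$. In types $A$–$D$ they include the Drinfeld–Serre relations [NT]. In the exceptional types we take them as the Serre relations.

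The graded dual of $L(\psi)$, twisted by the mirror, is again $L(\psi)$. So the mirror of an operator identity is again an identity. In particular,
$$\zeta_{ji}(w,z)\,e_i(z)e_j(w)=-\zeta_{ij}(z,w)\,e_j(w)e_i(z)\tag6$$
and its mirror hold on $L(\psi)$.

### Fusion

We follow Hernandez's deformation method [H]. First suppose $S(\psi)\cap S(\eta)=\emptyset$. Then the formulas
$$e(z)\otimes1+\phi(z)\otimes e(z),\qquad f(z)\otimes\phi(z)+1\otimes f(z),\qquad \phi(z)\otimes\phi(z)$$
make sense on the super tensor product $L(\psi)\otimes L(\eta)$. They satisfy (1) and (2); the cross terms cancel because $g_{ij}(z,w)g_{ji}(w,z)=1$.

The supports are disjoint, so test functions separate the two summands of each current. The factors $\phi(z)$ are invertible on the relevant supports. Hence the top vector generates the module, and it spans the space of vectors killed by all $e_i$. Thus the tensor product is $L(\psi\eta)$.

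In general, put $\psi_u(z)=\psi(uz)\eta(z)$, and form the quotient of the Verma module by its radical over $\mathbb C[u^{\pm1}]$. The finiteness argument shows that its graded pieces are finitely generated. They are torsion-free, hence free.

For $u$ outside a countable set, the fibre is $L(\psi_u)=L(\psi(uz))\otimes L(\eta)$. The characteristic polynomials of linear combinations of coefficients of the $\phi_i^\pm$ are Laurent polynomials in $u$. So the fibre at $u=1$ is a highest weight module with $q$-character $\chi_q(L(\psi))\chi_q(L(\eta))$. This proves A(1).

### Asymptotic modules

The construction is modelled on the shift homomorphisms used in [HZ]. Let $\psi^\circ_i=1/(z-1)$, and let $\psi^\circ_j=1$ for $j\ne i$. Formula (5) still defines $B_{\psi^\circ}$; let $\mathcal N$ be its radical.

The monomial $Q_{i,b}/Q_{i,1}$ has $\psi_i=c(z-b)\psi_i^\circ$ with $c^2b=1$. Therefore
$$B_\psi(R,P)=B_{\psi^\circ}\Big(R\prod_{j_a=i}c(x_a-b),\,P\Big).$$
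So $\mathcal N$ lies in the radical of $B_\psi$. In a given degree they are equal for $b$ outside a finite subset of $\Gamma$, because the product is then invertible modulo $J$.

Taking $b\notin\Gamma$ shows that $\mathcal N$ is stable under all $f_j$. It is stable under colour-symmetric polynomials, hence under the $\phi_j$ for every $b$. It is stable under the $e_j$ for every $b$, because $e_j[R]$ depends on $R$ and $\psi$ only through $R\psi_j$.

Define $W_{i,b}$ to be the Verma module modulo $\mathcal N$. The action of the symmetric polynomials on it does not depend on $b$, so (4) gives A(2). Every monomial has total degree zero in the $Q_{i,a}$ for each $i$. So the factors $\chi_i/Q_{i,1}$ cancel under the substitution, and A(3) follows from the injectivity of $\chi_q$. ∎

## 4. One node at a time

Fix a node $j$. A *$j$-level* is a coset of $\mathbb Z\alpha_j$ in $\mathbb Z\Pi$, or the part of a module with degrees in that coset.

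Each level is a module over the subalgebra $U_j$ generated by $e_j$, $f_j$ and all the $\phi_i$. The top level $L_j(m)$ of $L(m)$ is the simple $U_j$-module with highest monomial $m$.

Suppose $j=0$ is isotropic. Then $\phi_0$ acts on $L_0(m)$ by the scalar $\psi_0$, so (2) and (6) are Clifford relations. Hence $L_0(m)$ is the exterior algebra on $\mathbb C[z^{\pm1}]/(d_0)$, and
$$\chi_q(L_0(m))=m\prod_{r=1}^d(1+A_{0,a_r}^{-1}).\tag7$$

**Lemma 1.** If $m$ is $j$-dominant, every $j$-level of $L(m)$ is finite-dimensional.

*Proof.* The polynomial $\widetilde P$ is skew-symmetric in the variables of each colour. Draw an arrow $x_a\to x_b$ when $\zeta_{j_bj_a}(x_b,x_a)=0$. Then $\widetilde P$ vanishes at every point with a directed cycle, because in any ordering of the variables some arrow of the cycle points forward. These are the Feigin–Odesskii wheel conditions.

Fix the numbers of variables of the other colours, and call those variables $w$. We show that (5) vanishes when there are many variables of colour $j$.

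Integrate the colour-$j$ variables first, from the innermost contour outwards. By continuity, we may assume that the $w$'s and the poles of $\psi_j$ lie in distinct $\Gamma$-orbits and that the poles are simple. If $j$ is non-isotropic, we keep a zero of $\psi_j$ at $a/\theta_j$ for each pole $a$.

Each pole of $\psi_j$ gives a starting point $a$. So does each variable $w$ of colour $k\sim j$, with $a=w/q_{jk}$. Put $t=q_{jj}$, and attach a chain to each starting point:

| node $j$ | chain from a pole | chain from $w$ |
|---|---|---|
| isotropic | $a$ | $a$ |
| even | $a$ | $a,\ a/t,\ \dots,\ a/t^{h_{jk}-1}$ |
| black | $a,\ at$ | $a,\ at$ |

We claim that in every surviving term, the variables integrated so far occupy distinct points that form initial segments of chains.

Assume this holds, and consider the next variable. Inside its annulus, the denominator can vanish only at starting points and at heads of arrows from occupied points. These zeros are simple. Those at occupied points are cancelled by skew-symmetry. Those outside the chains are cancelled as follows.

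- For a chain from a pole, the point $a/\theta_j$ is a zero of $\psi_j$.
- For a chain from $w$, the point $a/t^{h_{jk}}$ equals $q_{jk}w$ by (R1). It closes a cycle through $w$.
- For black $j$, the points $at^2$ and $a/t$ close the cycles $a\to at\to at^2\to a$ and $a\to at\to a/t\to a$.

Only the next point of a chain remains, which proves the claim. So (5) vanishes once the number of colour-$j$ variables exceeds the total length of the chains. ∎

**Lemma 2.** The $q$-character of a finite-dimensional $j$-level of $L(m)$ is $j$-regular.

*Proof.* Fix $a$. Group together the spaces $L_{\mathbf x}$ whose multisets differ only in the multiplicity $n$ of $(j,a)$. Let $M=\bigoplus M_n$ be one such group. Since $g_{jj}(a,a)=\pm1$, the exponent $\nu_{j,a}$ has a constant value $-k$ on $M$. It suffices to show, for $k>0$, that $\sum_n\dim(M_n)\,x^n$ is divisible by $(1+x)^k$.

Let $e(z),f(z)$ be the parts of $e_j(z),f_j(z)$ supported at $a$. They preserve $M$. Put $h=-s_{jj}g_{jj}$. This function is holomorphic near $(a,a)$, with $h(z,z)=1$ and $h(z,w)h(w,z)=1$. By (6),
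$$f(w)f(z)=-h(z,w)f(z)f(w).$$

For $z$ near $a$, let $T(z)$ be multiplication by $\prod\gamma(z_l)$, taken over the variables of colour $j$. Here $\gamma(w)=h(z,w)^{1/2}$ near $a$, using the branch close to $1$, and $\gamma=1$ near the other relevant points. Then
$$T(z)f(w)=h(z,w)^{1/2}f(w)T(z),\qquad e(w)T(z)=h(z,w)^{1/2}T(z)e(w).$$

Let $\epsilon$ act on $M_n$ by $(-s_{jj})^n$, and put
$$\tilde e(z)=\epsilon T(z)e(z),\qquad \tilde f(z)=f(z)T(z),\qquad C(z)=\epsilon T(z)^2\phi_j(z).$$
Substitution shows that the $\tilde e$'s anticommute, the $\tilde f$'s anticommute, $C(z)$ commutes with both, and
$$\{\tilde e[P],\tilde f[R]\}=\operatorname{Res}_{z=a}PR\,C\,dz .$$

Consider the matrix $\big(\operatorname{Res}_a(z-a)^{r+s}C\,dz\big)_{0\le r,s<k}$, whose entries commute. Every eigenvalue of $C$ has a pole of order exactly $k$ at $a$. So at every joint eigenvalue, this matrix is anti-triangular with nonzero anti-diagonal. It is therefore invertible.

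Using its inverse, we obtain $k$ pairs of standard Clifford generators on $M$, of degrees $\pm1$. Hence $M$ is the tensor product of $\bigwedge\mathbb C^k$ with a graded space. ∎

Write $r_\alpha$ for the reflection in a non-isotropic root $\alpha$.

**Lemma 3.**

(a) If $L_j(m)$ is finite-dimensional, then $m$ is $j$-dominant.

(b) Every $j$-regular element of $\mathcal Y$ is a finite integer combination of the $\chi_q(L_j(m))$ with $m$ $j$-dominant.

(c) Let $j$ be non-isotropic and let $m$ be $j$-dominant. Then the set of degrees of $L(m)$ is invariant under $\mu\mapsto r_{\alpha_j}\mu-c\alpha_j$. The constant $c$ depends only on the coset of $m$ modulo the group generated by all the $A_{i,a}$.

*Proof.* Let $j$ be isotropic; only (b) needs proof. Multiplication by $A_{j,a}$ does not change $\psi_j$, so we may assume that all terms have the same $\psi_j$. The elements $1+A_{j,a}^{-1}$ are pairwise non-associate primes of $\mathcal Y$, because $j$ has a neighbour. So (b) follows from (7).

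Now let $j$ be non-isotropic. Write $A_b=A_{j,b}$, $\theta=\theta_j$ and $t=q_{jj}$. The $A_b$ are multiplicatively independent.

Choose a total order on $\mathbb C^\times$ with $b/\theta<b$ for all $b$. Order each coset $\{m_0\prod A_b^{-n_b}\}$ lexicographically, by comparing the exponents $n_b$ at the least $b$ where they differ.

*Claim.* If $\chi$ is $j$-regular, its least monomial $m$ in any such coset is $j$-dominant.

Fix $a$ and put $a_r=a\theta^{-r}$. On the orbit $a\theta^{\mathbb Z}$, the $j$-component of $A_{a_r}^{-1}$ has only a simple zero at $a_{r-1}$ and a simple pole at $a_{r+1}$.

We construct monomials $m_r=m\prod_{0\le s<r}A_{a_s}^{-k_s}$ of $\chi$, starting from $m_0=m$ and $k_{-1}=0$. By minimality of $m$, no $m_rA_{a_r}^{\,l}$ with $l>0$ occurs in $\chi$. Also $\nu_{j,a_r}(m_r)=\nu_{j,a_r}(m)-k_{r-1}$. Divisibility along the $A_{a_r}$-string through $m_r$ therefore lets us continue, with
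$$k_r\ge\max\big(0,\ k_{r-1}-\nu_{j,a_r}(m)\big).$$

Since $\chi$ has finitely many terms, $k_r=0$ for large $r$. Hence $\sigma(a):=\sum_{r\ge0}\nu_{j,a\theta^{-r}}(m)\ge0$ for every $a$. The total degree is zero, so $\sigma$ has finite support. The $j$-component of $m$ is then $\prod_a(Q_{j,a}/Q_{j,a\theta})^{\sigma(a)}$. This proves the claim, and with Lemma 2 it gives (a).

Define the integer $\operatorname{wt}(m)$ by $\prod_aa^{-\nu_{j,a}(m)}=t^{\operatorname{wt}(m)}$, whenever it exists. Dominant monomials have $\operatorname{wt}\ge0$, and $\operatorname{wt}(A_{k,a})=2(\alpha_k,\alpha_j)/(\alpha_j,\alpha_j)$.

Suppose that for each dominant $m$ we have a $j$-regular element $G(m)$, equal to $m$ times a polynomial in the $A_b^{-1}$ with constant term $1$. Subtracting these from a $j$-regular $\chi$ removes its dominant monomials, in order of decreasing weight. The remainder is zero by the claim. So the $G(m)$ span the $j$-regular elements. By Lemmas 1 and 2 we may take $G(m)=\chi_q(L_j(m))$, which proves (b).

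Alternatively, put $Y_a=Q_{j,a/\theta}/Q_{j,a}$. We may obtain $G(m)$ by replacing each factor $Y_a$ of $m$ with
$$Y_a(1+A_a^{-1})\quad(j\text{ even}),\qquad Y_a(1+A_a^{-1}+A_a^{-1}A_{at}^{-1})\quad(j\text{ black}).$$
These expressions are $j$-regular by inspection. Their lists of pairs $(\deg,\operatorname{wt})$ are invariant under $(\mu,h)\mapsto(\mu-h\alpha_j,-h)$.

By Lemmas 1 and 2, every level of $L(m)$ therefore has the same invariance. This gives (c), with $c=\operatorname{wt}(m)-2(\deg m,\alpha_j)/(\alpha_j,\alpha_j)$. ∎

## 5. Odd reflections

Let $0$ be isotropic. Primes refer to the base $\Pi'$. For Yangians of type $A$, odd reflections of highest weights and $q$-characters are due to Molev [Mo] and Lu [Lu].

We have
$$g'_{0j}=g_{0j}^{-1},\qquad g'_{jk}=g_{jk}\,g_{t_jt_k}\quad(j,k\sim0),\tag8$$
and the other $g_{jk}$ are unchanged. For $j\neq k$ this follows from (R2). For $j=k$ and $t=t_j$, (R1) leaves four possibilities for $(g_{jj},g'_{jj})$, and each satisfies (8):
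$$(1,\ g_{t^2}),\qquad(g_{t^{-2}},\ 1),\qquad(g_{1/t},\ g_{t^2}g_{1/t}),\qquad(g_{t^{-2}}g_t,\ g_t).$$

**Proposition 4.** The graded space $L(m)$ carries an action of $U'$ that makes it $L'(m')$. The generators of $U_0'$ act by formulas in the generators of $U_0$ that do not depend on $m$.

*Proof.* Write $\phi=\phi_0$ and $K=\phi(\infty)$. With $\xi$ as the test variable, put
$$E(u)=e_0\Big[\frac1{u-\xi}\Big],\qquad F(u)=f_0\Big[\frac1{u-\xi}\Big],\qquad \mathsf e=e_0[1],\qquad \mathsf f=f_0[\xi^{-1}]=-F(0).$$
Giving a current is equivalent to giving such a rational function, regular at $0$ and zero at $\infty$.

The $E$'s anticommute, the $F$'s anticommute, and $\phi$ commutes with both. Relation (2) at the node $0$ becomes
$$(v-u)\{E(u),F(v)\}=\phi(u)-\phi(v).\tag9$$
In particular, $\{\mathsf e,\mathsf f\}=K-K^{-1}$.

For $k\sim0$, put $u=z/t_k$ and $v=t_kz$. Relation (1) for $\phi_k$ and $e_0$ becomes
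$$t_k(x-u)\,\phi_k(z)E(x)\phi_k(z)^{-1}=(x-v)E(x)+(v-u)E(u).\tag{10}$$
In particular, $t_k\phi_k(z)E(v)=E(u)\phi_k(z)$. Define
$$N=N_k(z)=\phi(u)-(v-u)E(u)F(v)=\phi(v)+(v-u)F(v)E(u).$$
Then
$$NE(u)=\phi(v)E(u),\qquad E(u)N=\phi(u)E(u),\qquad N_k(\infty)=K=N_k(0)^{-1}.$$

Define the new currents at the node $0$ by
$$\phi_0'=\phi^{-1},\qquad E'(x)=F(x)\phi(x)^{-1},\qquad F'(x)=-E(x)\phi(x)^{-1}.$$
For $j\sim0$, with $t=t_j$ and $s=s_{0j}$, define
$$\phi'_j=N_j\phi_j,\qquad e_j'=\mathsf e\,e_j-st\,e_j\mathsf e,\qquad f'_j=\frac{t\,f_j\mathsf f-s\,\mathsf f f_j}{1-t^2}.$$
Leave the currents at the remaining nodes unchanged. They supercommute with $E$, $F$ and $\phi$, so all relations involving them are immediate.

In the computations we treat $e_j$ and $f_j$, for $j\sim0$, as even. The odd case follows by multiplying them by auxiliary Grassmann scalars. Put $X=e_j(w)$. Evaluating (6) on $1/(x-\xi)$ gives, for all $x$,
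$$e_j'(w)=(x-tw)E(x)X-(tx-w)XE(x).\tag{11}$$

The mirror sends $E'$ to $-F'$. By (11) at $x=0$, it sends $e'_j(w)$ to $(1-t^2)w\,f_j'(w)$. It fixes
$$\phi_k'(z)=\phi(u)\phi_k(z)-t_k^{-1}(v-u)E(u)\phi_k(z)F(u).$$
So it suffices to check one relation from each mirror pair.

*Step 1: the node $0$.* Relation (1) for $\phi'_0$ is clear, and (9) for the new currents follows from (9).

By (11), $E(x)e_j'(w)=-g_t(x,w)\,e'_j(w)E(x)$. So $F'(x)$ anticommutes with $e'_j(w)$, as (2) requires.

By (9), $(x-v)[N,E(x)]=(v-u)E(u)\big(\phi(x)-\phi(v)\big)$. Hence
$$N\big((x-v)E(x)+(v-u)E(u)\big)=(x-v)E(x)N+(v-u)E(u)\phi(x).$$
Divide by $\phi(x)$ and use $E(u)=E(u)\phi(u)^{-1}N$. This gives (10) with $\phi'_k,F'$ in place of $\phi_k,E$, which is relation (1) for $\phi'_k$ and $f_0'$.

*Step 2: relation (1) for $j,k\sim0$.* Put $Z=(v-u)E(u)XF(v)E(u)$. Since $X$ commutes with $F$, the two expressions for $N$ give
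$$NE(u)X=g_t(v,w)\big(E(u)XN-Z\big),\qquad NXE(u)=g_t(u,w)\,XE(u)N-Z.$$
Use (11), first at $x=v$ and then at $x=u$. The terms in $Z$ cancel:
$$\begin{aligned}\phi'_k(z)e'_j(w)\phi'_k(z)^{-1}&=t_k^{-1}g_{kj}(z,w)\,N\big((v-tw)E(u)X-(tv-w)XE(u)\big)N^{-1}\\&=g_{kj}(z,w)\,\frac{tv-w}{t_k(u-tw)}\,e'_j(w).\end{aligned}$$
The last fraction is $g_{tt_k}(z,w)$, as (8) requires.

*Step 3: relation (2) for $j,k\sim0$.* Put $Y=f_k(w')$ and $C=[X,Y]$. Using $[\mathsf f,X]=[\mathsf e,Y]=0$, $KX=tXK$ and $KY=t_k^{-1}YK$, we find
$$\{\mathsf eX-tX\mathsf e,\ t_kY\mathsf f-\mathsf fY\}=t_k\,\mathsf eC\mathsf f-t\,\mathsf fC\mathsf e-\mathsf{ef}C-tt_k\,C\mathsf{ef}+C\Big(\frac t{t_k}K-tt_kK^{-1}\Big).$$
This vanishes for $j\ne k$.

For $j=k$, call the right side $\mathcal D(C)$. By linearity, it suffices to prove $\mathcal D(\phi_j)=(1-t^2)\phi'_j$. Put $\alpha=(v-u)E(u)$ and $\beta=(1-t^2)F(v)$. From (1) and (9),
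$$t\,\phi_j\mathsf e\phi_j^{-1}=\mathsf e+\alpha,\qquad t\,\phi_j\mathsf f\phi_j^{-1}=\mathsf f+\beta,\qquad \{\mathsf f,\alpha\}=(t^2-1)\big(\phi(u)-K^{-1}\big).$$
Therefore
$$\mathcal D(\phi_j)\phi_j^{-1}=-\{\mathsf e,\mathsf f\}-\{\mathsf f,\alpha\}-\alpha\beta+K-t^2K^{-1}=(1-t^2)N_j .$$

*Step 4: simplicity and the highest weight.* A graded subspace stable under the new currents is stable under $\phi$, $E$ and $F$, hence under $\phi_k=N_k^{-1}\phi_k'$. It is stable under $e_j$ and $f_j$ by the identity $\{\mathsf f,e'_j\}=(t-t^{-1})e_jK^{-1}$ and its mirror. So it is $0$ or $L(m)$.

Let $\omega'$ be the lowest vector of $L_0(m)$. It is killed by $F$, and by every $e'_j$ for degree reasons. So it is an eigenvector of $\phi'_k(z)$, for $k\sim0$, with eigenvalue
$$\psi_0(z/t_k)\,\psi_k(z)\prod_rg_{t_k}(z,a_r)^{-1}.$$
This is the function in (3).

The span of the words in the $f'_i$ applied to $\omega'$ is stable under all the new currents, so it equals $L(m)$. On this span the $\phi_i'$ act by (4), so they commute. Thus we have obtained $L'(m')$. ∎

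Let $\tau$ be the substitution $Q_{0,a}\mapsto Q_{0,a}^{-1}\prod_{j\sim0}Q_{j,t_ja}$. Define a ring homomorphism from $\mathcal Y$ to its fraction field by
$$\rho(m)=\tau(m)\prod_a(1+A_{0,a})^{\nu_{0,a}(m)} .$$
This is a cluster mutation. Part (b) below is a version of the invariance of upper bounds in [BFZ].

**Lemma 5.**

(a) The map $\rho$ sends the $q$-character of each $0$-level of $L(m)$ to that of the same level of $L'(m')$.

(b) If $\chi\in\mathcal Y$ is regular, then $\rho\chi$ lies in $\mathcal Y$ and is regular for $\Pi'$.

*Proof.* We have $A'_{0,a}=A_{0,a}^{-1}$, $\rho(A_{0,a})=A_{0,a}$ and $m'=\tau(m)\prod_rA_{0,a_r}^{-1}$. So (7) gives
$$\rho\,\chi_q(L_0(m))=m'\prod_r(1+A_{0,b_r})=\chi_q'(L_0'(m')).\tag{12}$$

By Lemma 1, each $0$-level has a finite $U_0$-composition series. By Proposition 4 this series is also $U_0'$-stable, and a factor $L_0(n)$ becomes $L'_0(n')$. This proves (a).

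By Lemma 3(b) and (12), $\rho\chi$ lies in $\mathcal Y$ and is $0$-regular for $\Pi'$. Now fix $j\ne0$ and $b\in\mathbb C^\times$. Write $\chi^{(k)}$ for the part of $\chi$ with $\nu_{j,b}=k$, and set
$$\operatorname{val}(\chi)=\min_k\big(k+\operatorname{ord}_{1+A_{j,b}}\chi^{(k)}\big).$$
This is a valuation, because $1+A_{j,b}$ is a prime that is homogeneous of degree $0$ for $\nu_{j,b}$. Regularity at $(j,b)$ means $\operatorname{val}\ge0$. The elements satisfying it are spanned by the products $m(1+A_{j,b})^k$ with $k\geq0$ and $\nu_{j,b}(m)+k\ge0$.

Let $\operatorname{val}'$ be the analogous valuation for $\Pi'$. It suffices to prove
$$\operatorname{val}'(\rho m)=\nu_{j,b}(m),\qquad \operatorname{val}'\big(\rho(1+A_{j,b})\big)\ge1.$$
For $j\not\sim0$ both statements are clear, since $\rho(A_{j,b})=A'_{j,b}$.

For $j\sim0$, put $A_\pm=A_{0,\,bt_j^{\pm1}}$, so that $\nu_{j,b}(A_\pm)=\pm1$. Then $\operatorname{val}'(1+A_{0,a})$ is $-1$ for $a=b/t_j$, and $0$ otherwise. Also $\nu_{j,b}(\tau m)=\nu_{j,b}(m)+\nu_{0,b/t_j}(m)$. This gives the first statement.

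By (8), $A'_{j,b}=\tau(A_{j,b})A_-$. Hence
$$\rho(1+A_{j,b})=\frac{(1+A'_{j,b})+A_++A'_{j,b}A_-^{-1}}{1+A_+}.$$
Each of the three summands of the numerator has valuation $1$, and the denominator has valuation $0$. This gives the second statement. ∎

## 6. Proofs of Theorems B and C

**Lemma 6.** Let $\Omega\subset\mathbb Z\Pi$ satisfy the following conditions.

(i) For each $\Pi'\in\mathcal B$, the set $\Omega$ lies in finitely many cones $\mu-\mathbb N\Pi'$.

(ii) For each simple root $\gamma$ of $\mathfrak g_{\bar0}$, the set $\Omega$ is a finite union of sets, each invariant under an affine map with linear part $r_\gamma$.

Then $\Omega$ is finite.

*Proof.* By (ii), the set of linear functionals bounded above on $\Omega$ is invariant under the Weyl group of $\mathfrak g_{\bar0}$. Let $w_0$ be the longest element of this group, and let $\operatorname{ht}$ be the height function of $\Pi$.

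By (R3), $-w_0\Pi\in\mathcal B$. So $-\operatorname{ht}\circ\,w_0$ is bounded above on $\Omega$, and hence so is $-\operatorname{ht}$. Together with (i) for $\Pi$, this makes $\Omega$ finite. ∎

**Proof of Theorem B.** By Proposition 4, odd reflections preserve the graded space $L(m)$. If it is finite-dimensional, Lemma 3(a) gives the dominance conditions.

Conversely, assume these conditions, and let $\Omega$ be the set of degrees of $L(m)$. It satisfies (i) by Proposition 4 and (ii) by Lemma 3(c). So $\Omega$ is finite, and $L(m)$ is finite-dimensional. ∎

**Proof of Theorem C.** The $q$-characters of finite-dimensional modules are regular by Lemma 2.

Conversely, let $\chi\in\mathcal Y$ be regular. By Theorem A(1), there is a unique expansion
$$\chi=\sum_{m\in\Sigma}c_m\,\chi_q(L(m)),\qquad c_m\ne0,$$
in $\widehat{\mathcal Y}$. Each $m\in\Sigma$ is a monomial of $\chi$ times a product of the $A_{i,a}^{-1}$. We must show that $\Sigma$ is finite and that each $L(m)$ is finite-dimensional.

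*Step 1. For every node $j$, all $m\in\Sigma$ are $j$-dominant, and each $j$-level contains finitely many of them.*

Use descending induction on levels. For a level $\Lambda$ we have
$$\chi|_\Lambda-\sum_{m\text{ in higher levels}}c_m\,\chi_q(L(m))|_\Lambda=\sum_{\deg m\in\Lambda}c_m\,\chi_q(L_j(m)).$$
By induction and Lemmas 1 and 2, the left side lies in $\mathcal Y$ and is $j$-regular. By Lemma 3(b), it is a finite combination of the $\chi_q(L_j(n))$ with $n$ dominant. By triangularity, this combination is the right side.

*Step 2. For an odd reflection, the expansion of $\rho\chi$ is $\sum c_m\chi'_q(L'(m'))$.*

By Step 1, each $0$-level receives finitely many contributions. So Lemma 5(a) shows that this sum equals $\rho\chi$ level by level.

By Lemma 5(b), $\rho\chi$ is regular. So Step 1 applies to it, and its own expansion for $\Pi'$ also has finitely many terms in each $0$-level. The two bases induce the same order on $0$-levels, and in both sums the levels are bounded above.

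If the two sums had different coefficients, a highest level where they differ would give a finite linear relation among the $\chi_q'(L'_0(n))$. This is impossible by triangularity.

*Step 3. Conclusion.*

Iterating Step 2, we may apply Step 1 in every base of $\mathcal B$. Let $\Omega$ be the union of the sets of degrees of the $L(m)$, for $m\in\Sigma$.

In each base of $\mathcal B$, the reflected highest monomials arise from finitely many monomials by multiplying by the $A_{i,a}^{-1}$ of that base. This gives condition (i) of Lemma 6. These monomials are dominant at every node and lie in finitely many cosets, so Lemma 3(c) gives condition (ii).

Hence $\Omega$ is finite. So every $L(m)$ with $m\in\Sigma$ is finite-dimensional. The set $\Sigma$ has finitely many elements in each degree, so it is finite. ∎
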